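\documentclass[12pt,leqno,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sy}{\mathbb S}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathcal E}
\newcommand{\K}{\mathcal K}
\newcommand{\Ri}{\mathcal R}
\newcommand{\dist}{\operatorname{dist}}

\title{Three spheres inequality and stable determination of inclusions for almost every anisotropic elastic material}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study unique continuation for Kirchhoff--Love plates and for linearly elastic bodies in any dimension, with no restriction on the anisotropy. We prove that every H\"older continuous, strongly convex tensor satisfies the three spheres inequality almost surely after a random perturbation, which may be taken arbitrarily small in any prescribed $C^k$ norm. The exponent in the inequality is deterministic. As a consequence, for almost every anisotropic material, one boundary measurement determines a rigid inclusion in a plate, or a cavity in a solid body, with log-log stability. The proof uses a dimension count instead of Carleman estimates.

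\medskip
\noindent\textbf{Mathematics Subject Classification (2020)}: Primary 35B60. Secondary 35Q74, 35R30, 35R60.

\medskip
\noindent\textbf{Keywords}: Inverse problems, anisotropic elasticity, elastic plates, unique continuation, random coefficients.
\end{abstract}

\section{Introduction}

A hidden defect in a plate or in a solid body can be sought by loading the boundary and recording how it moves. Proofs that one such test determines the defect rest on unique continuation. Stability estimates rest on its quantitative form, the \emph{three spheres inequality}. The equations concerned are
\begin{equation}\label{eqs}
\operatorname{div}\operatorname{div}(\PP\nabla^2u)=0\quad\text{in }\R^2,
\qquad
\operatorname{div}\big(\PP(\nabla u)^{\rm sym}\big)=0\quad\text{in }\R^d,
\end{equation}
and for anisotropic tensors $\PP$ this inequality is the main obstacle.

For plates, Morassi, Rosset and Vessella \cite{MRV2} proved log-log stability for a rigid inclusion of class $C^{3,1}$. Their tensor is of class $C^{1,1}$ and obeys a \emph{dichotomy condition}: the complex characteristic roots are simple everywhere, or double everywhere. This condition comes from the Carleman estimates of \cite{MRV1}. It is not generic, because a transversal zero of the discriminant survives small perturbations. The rate was later improved to a single logarithm for isotropic plates \cite{ARV,MRV3}.

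For solid bodies, quantitative unique continuation is known in the isotropic case \cite{AM,LNUW}, where it gives log-log stability for cavities \cite{MR}. Plane anisotropic systems have been treated under restrictions on the roots \cite{NW,KNS}. To our knowledge, no three spheres inequality has been available for general non-analytic anisotropic tensors in three dimensions, however smooth. Classical counterexamples explain the difficulty. Unique continuation can fail for smooth elliptic operators with multiple characteristics \cite{Pl1}, and for scalar equations with H\"older coefficients \cite{Pl2,Mi}.

We show that for \eqref{eqs} any such failure is exceptional. Take \emph{any} strongly convex tensor of class $C^\alpha$, $\alpha>0$, and add to it a small random series of bumps. Then, with probability one, all solutions satisfy
\begin{equation}\label{intro3}
\sup_{B_{2r}}|U|\le C\Big(\sup_{B_r}|U|\Big)^{\theta}\Big(\sup_{B_{\Lambda r}}|U|\Big)^{1-\theta}
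\end{equation}
in all small balls, where $U$ is the strain (Theorem \ref{main}). The numbers $\theta$ and $\Lambda$ are deterministic. The property is thus prevalent in the spirit of \cite{HSY}. From \eqref{intro3} we derive the estimate
\[
d_{\mathcal H}(\overline{D_1},\overline{D_2})\le C(\log|\log\epsilon|)^{-\mu}
\]
for rigid inclusions in plates and for cavities in bodies of any dimension (Theorem \ref{stab}). Here $\epsilon$ is the error in one boundary measurement.

The mechanism is the following. Suppose that a solution drops steeply across a large surface. The random bumps on the side where it is large scatter fields to the side where it is small, and these fields must all be cancelled by the distant boundary values. But those boundary values have only about $(R/\log M)^{d-1}$ effective degrees of freedom, where $e^{R}$ is the ratio of the largest to the smallest relevant amplitude and $M$ is their relative distance. If the drop is too steep, there are many more conditions than unknowns, and the cancellation is improbable simultaneously for all solutions. An isoperimetric argument turns this bound on steep drops into \eqref{intro3}.

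Several ideas are borrowed. The count of degrees of freedom adapts the determinant argument of Colding and Minicozzi \cite{CM} and Li \cite{Li}. Playing a net against a small ball probability is a standard method for random matrices \cite{RV}. Randomness was used to obtain unique continuation on the lattice $\Z^2$ by Ding and Smart \cite{DS}, and to regularize non-self-adjoint operators by Hager and Sj\"ostrand \cite{HS}. The application to inverse problems follows the scheme of \cite{ABRV,ARRV,MRV2}.

The result has limits. It does not decide whether a given tensor has the property. The constant $C$ is random. The proof needs the size of the bumps to decay only polynomially, with an arbitrary exponent, as their scale decreases. We do not claim strong unique continuation or a single logarithmic rate.

Section 2 fixes the notation. In Section 3 we state the theorems and deduce the three spheres inequality from two propositions, which are proved in Section 4. Section 5 treats the inverse problems. The Appendix contains a lemma on constant tensors.

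\section{Notation}

We treat two models together.
\begin{itemize}
\item[(P)] \emph{Plates}: $d=2$, $m=2$, $u$ is scalar and $\E u=\nabla^2u$.
\item[(E)] \emph{Elastic bodies}: $d\ge2$, $m=1$, $u$ has values in $\R^d$ and $\E u=(\nabla u)^{\rm sym}$.
\end{itemize}
In both cases $\E u$ has values in the space $\Sy$ of symmetric $d\times d$ matrices. The kernel $\Ri$ of $\E$ consists of the affine functions in (P), and of the infinitesimal rigid motions in (E). On a bounded Lipschitz domain the Korn--Poincar\'e inequality holds:
\begin{equation}\label{korn}
\inf_{g\in\Ri}\|u-g\|_{H^m}\le C\|\E u\|_{L^2}.
\end{equation}
A \emph{tensor} is a map $\PP$ from $\R^d$ to the space $\mathcal L$ of self-adjoint linear maps of $\Sy$. A function $u\in H^m_{loc}(\mathcal O)$ is a \emph{solution} in the open set $\mathcal O$ if
\[
\int\PP\,\E u\cdot\E\varphi=0\qquad\text{for every }\varphi\in C_c^\infty(\mathcal O).
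\]
We then call $U=\E u$ a \emph{$\PP$-strain}, or simply a strain, in $\mathcal O$.

\subsection{A priori information}

\noindent\emph{i) The reference tensor.} For some $0<\alpha<1$ and $\gamma>0$,
\begin{equation}\label{class}
\PP_0\,\xi\cdot\xi\ge\gamma|\xi|^2\quad(\xi\in\Sy),\qquad \|\PP_0\|_{C^\alpha(\R^d)}\le\gamma^{-1}.
\end{equation}

\noindent\emph{ii) The random perturbation.} Fix any $s>\alpha$ and a function $\chi\in C_c^\infty(B_{1/2})$ with $\chi\ge0$, $\int\chi=1$. Let $h_{j,z}$, for $j\ge0$ and $z\in2^{-j}\Z^d$, be independent and uniformly distributed in a unit cube of $\mathcal L$ centered at $0$. Set
\begin{equation}\label{random}
\PP(x)=\PP_0(x)+\kappa\sum_{j\ge0}2^{-js}\sum_{z\in2^{-j}\Z^d}h_{j,z}\,\chi\big(2^j(x-z)\big).
\end{equation}
For $s'<s$ the perturbation has $C^{s'}$ norm at most $C_{s'}\kappa$. We take any $\kappa\in(0,1]$ so small that all realizations satisfy \eqref{class} with $\gamma/2$ in place of $\gamma$. Every tensor below, constant or not, satisfies these bounds.

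We call $d,\alpha,\gamma,s,\chi$ the \emph{a priori data}. Unless otherwise stated, constants $c,C>0$ depend on them only.

\medskip
\noindent\emph{iii) The domain, the inclusions and the load.} These enter only in Theorem \ref{stab}. The body $\Omega$ is a bounded Lipschitz domain with connected boundary, and $\Sigma\subset\partial\Omega$ is nonempty and relatively open. An \emph{admissible inclusion} is a domain $D\subset\Omega$ with $\dist(D,\partial\Omega)\ge\rho_0$, whose boundary is connected and of class $C^{1,1}$ with fixed constants $\rho_0,M_0$. The load is a nonzero bounded functional $f$ on $H^m(\Omega)$ which vanishes on $H_0^m(\Omega)+\Ri$. The displacement $u$ satisfies
\begin{equation}\label{direct}
\int_{\Omega\setminus\overline D}\PP\,\E u\cdot\E\varphi=f(\varphi).
\end{equation}
In (P) the inclusion is \emph{rigid}: $u$ and the test functions $\varphi$ belong to $H^2(\Omega)$ and are affine in $D$. In (E) it is a \emph{cavity}: $u$ and $\varphi$ belong to $H^1(\Omega\setminus\overline D)$. In both cases $u$ exists and is unique modulo $\Ri$.

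We measure the error in the trace norm. Two displacements $u_1,u_2$ \emph{differ by at most $\epsilon$ on $\Sigma$} if there are $g\in\Ri$ and $z$ with $\|z\|_{H^m(\Omega)}\le\epsilon$ such that $u_1-u_2-g-z$ has zero trace on $\Sigma$. In (P) the trace includes the normal derivative.

\section{Statement and proof of the main result}

\begin{theo}[Three spheres inequality]\label{main}
Let $\PP$ be given by \eqref{random}. There exist $\theta\in(0,1)$ and $\Lambda>2$, depending only on the a priori data, such that almost surely the following holds. For every bounded set $\mathcal B\subset\R^d$ there is $C=C(\PP,\mathcal B)$ such that
\begin{equation}\label{3s}
\sup_{B_{2r}(\bar x)}|U|\le C\Big(\sup_{B_r(\bar x)}|U|\Big)^{\theta}\Big(\sup_{B_{\Lambda r}(\bar x)}|U|\Big)^{1-\theta}
\end{equation}
for all $\bar x\in\mathcal B$, all $0<r\le1/\Lambda$ and all bounded strains $U$ in $B_{\Lambda r}(\bar x)$.
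\end{theo}

Iterating \eqref{3s} along chains of balls, and using the interior estimate \eqref{schauder} below, we obtain the form of the inequality used in \cite{MRV2}.

\begin{cor}\label{cor}
Almost surely, for $x\in\mathcal B$, $0<r_1<r_2<r_3\le1$ and every solution $u$ in $B_{r_3}(x)$ with finite energy,
\[
\int_{B_{r_2}(x)}|\E u|^2\le C\Big(\int_{B_{r_1}(x)}|\E u|^2\Big)^{\theta'}\Big(\int_{B_{r_3}(x)}|\E u|^2\Big)^{1-\theta'}.
\]
Here $\theta'\in(0,1)$ depends only on the a priori data and the ratios of the radii, while $C$ depends also on $\PP$ and $\mathcal B$. Almost surely, a solution in a connected open set which vanishes in a ball vanishes identically.
\end{cor}

\begin{theo}[Stability result]\label{stab}
Almost surely there exist $C,\mu>0$, depending on $\PP,\Omega,\Sigma,f,\rho_0,M_0$, with the following property. Let $D_1,D_2$ be admissible rigid inclusions in model {\rm(P)}, or admissible cavities in model {\rm(E)}. If the corresponding solutions of \eqref{direct} differ by at most $\epsilon\in(0,e^{-2})$ on $\Sigma$, then
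\[
d_{\mathcal H}(\overline{D_1},\overline{D_2})+d_{\mathcal H}(\partial D_1,\partial D_2)\le C(\log|\log\epsilon|)^{-\mu}.
\]
\end{theo}

Theorem \ref{main} follows from two propositions. The first is deterministic and covers strains of at most logarithmic growth rate.

\begin{prop}[Slow growth]\label{slow}
For each $\eta>0$ there are $c_*,C_*>0$ such that the following holds. Let $U$ be a strain in $B_{4t}(x_0)$ with
\[
|U(x_0)|=1,\qquad |U|\le e^N,\qquad C_*\le N\le c_*\log(1/t).
\]
Then $\sup_S|U|\ge e^{-C_*N}$ for every $S\subset B_t(x_0)$ with $|S|\ge\eta|B_t|$.
\end{prop}

For the second, let $w$ be a negative power of $2$ and put $\ell=\log(1/w)$. The \emph{cells} are the closed cubes of side $w$ centered at the points of $3w\Z^d$. Two cells are \emph{neighbors} if their centers are at distance $3w$. Divide each cell into closed \emph{small cubes} of side $w^2$. Given $U$ and $\lambda>0$, a cell is \emph{$\lambda$-bright} if $\max|U|\ge\lambda$ on at least half of its small cubes. It is \emph{$\lambda$-dark} if $\max|U|\le\lambda$ on at least half of them. Every cell has at least one of these two properties.

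\begin{prop}[Steep drops are few]\label{steep}
There are $\Gamma,C_0\ge1$, depending only on the a priori data, with the following property. Fix $M\ge4$ and a bounded set $\mathcal B$. Almost surely, the statement below is true for all sufficiently small $w$.

Let $z\in3w\Z^d\cap\mathcal B$, let $t\le1/M$ be a positive multiple of $w$, let $1\le R\le w^{-2}$ be an integer and let $\lambda>0$. Let $U$ be a strain in $B_{Mt}(z)$ with $|U|\le\lambda e^R$. Then the number of pairs of neighbors $Q,Q'\subset B_t(z)$ such that $Q$ is $\lambda$-bright and $Q'$ is $w^\Gamma\lambda$-dark is at most
\begin{equation}\label{count}
C_0\Big(1+\frac{R}{\ell\log M}\Big)^{d-1}.
\end{equation}
\end{prop}

\begin{proof}[Proof of Theorem \ref{main}]
We shall choose a large $M$, depending only on the a priori data, and set $\Lambda=25dM$. We work on the event that Proposition \ref{steep} holds for this $M$ and for all balls $\mathcal B$ of integer radius centered at $0$.

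Let $a>0$ and $b$ be the suprema of $|U|$ on $B_{2r}(\bar x)$ and on $B_{\Lambda r}(\bar x)$. It suffices to find a deterministic $C_1$ and a random $N_0$ such that
\begin{equation}\label{goal}
N\ge N_0,\quad b\le e^Na\quad\Longrightarrow\quad\sup_{B_r(\bar x)}|U|\ge e^{-C_1N}a.
\end{equation}
Indeed, the choice $N=N_0+\log(b/a)$ gives \eqref{3s} with $\theta=1/(1+C_1)$.

\medskip\noindent\textbf{Step 1. Normalization.}
Put $\nu=N/r$. The function $|U(x)|e^{-\nu|x-\bar x|}$ attains its maximum at some $x_0$ with $|x_0-\bar x|\le3r$. Multiplying $U$ by a constant, we get
\begin{equation}\label{norm}
|U(x_0)|=1,\qquad a\le e^{2N},\qquad |U(x)|\le e^{\nu|x-x_0|}\quad\text{in }B_{\Lambda r}(\bar x).
\end{equation}
So we must show that $\sup_{B_r(\bar x)}|U|\ge e^{-CN}$. If $16N\le c_*\log(1/(4r))$, this is Proposition \ref{slow} with $t=4r$ and $S=B_r(\bar x)$. We may therefore assume that $\log(1/r)\le CN$.

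Choose $w$ with
\begin{equation}\label{wchoice}
M\nu w\le\ell\le4M\nu w.
\end{equation}
If $N_0$ is large, then $w$ is as small as we need. Moreover $\ell\le\log(4M\nu)\le CN$, with $C$ independent of $M$.

Let $z\in3w\Z^d$ be a point nearest to $x_0$. For $t=3w2^i$, let $\mathcal Q_t$ be the family of cells whose centers satisfy $|x-z|_\infty\le t$. Fix $\eta=\eta(d)\in(0,\frac12)$ so small that, for $5r\le t<10r$ and $w/r$ small, more than a fraction $\eta$ of these cells lie in $B_r(\bar x)$. With a constant $C_2$ independent of $M$, we shall prove
\begin{equation}\label{claim}
\text{at least a fraction $1-\eta$ of the cells of $\mathcal Q_t$ are $e^{-C_2M\nu t}$-bright.}
\end{equation}

\medskip\noindent\textbf{Step 2. The first scale.}
Take $t_0=3w2^{i_0}\in(cMw/2,cMw]$, where $c$ is small and independent of $M$. By \eqref{wchoice}, $c\ell/8\le\nu t_0\le c\ell$. Since $\ell\le CN$, we have $t_0\le r$ for small $c$. In particular $w/r\le2/(cM)$.

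The cells of $\mathcal Q_{t_0}$ lie in $B_{3dt_0}(x_0)$. If more than a fraction $\eta$ of them are not $\lambda$-bright, then $|U|<\lambda$ on a fixed fraction of this ball. By \eqref{norm}, Proposition \ref{slow} applies to this ball with $12d\nu t_0$ in place of $N$, provided $c$ and $w$ are small. It gives $\lambda\ge e^{-C\nu t_0}$. Hence \eqref{claim} holds for $t_0$ if $C_2$ is large.

\medskip\noindent\textbf{Step 3. Doubling the scale.}
Assume \eqref{claim} for $t/2$, where $2t_0\le t<10r$, and put $J=t/w\ge cM$. At the level $\lambda=e^{-C_2M\nu t/2}$, at least a fraction $2^{-d-1}$ of the cells of $\mathcal Q_t$ are bright.

Consider any level $\lambda\ge e^{-C_2M\nu t}$ at which the bright fraction lies between $2^{-d-1}$ and $1-\eta$. By the discrete isoperimetric inequality in a box, $\mathcal Q_t$ contains at least $c_1J^{d-1}$ pairs of neighbors $Q,Q'$ such that $Q$ is $\lambda$-bright and $Q'$ is not. Here $c_1=c_1(d)$.

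Apply Proposition \ref{steep} with $2dt$ in place of $t$. The ball $B_{2dMt}(z)$ lies in $B_{\Lambda r}(\bar x)$. By \eqref{norm} and \eqref{wchoice} we may take
\[
R=\lceil(C_2+3d)M\nu t\rceil\le2(C_2+3d)\,\ell J .
\]
Also $R\le w^{-2}$ for small $w$, because $\nu t\le10N$ and $N\le\ell/w$. Thus $Q'$ is $w^\Gamma\lambda$-dark in at most
\begin{equation}\label{exc}
C_0\Big(1+\frac{2(C_2+3d)J}{\log M}\Big)^{d-1}\le\frac{c_1}2J^{d-1}
\end{equation}
of these pairs. The inequality holds once $M$ is large in terms of $C_2$, since $J\ge cM$. Therefore, lowering the level from $\lambda$ to $w^\Gamma\lambda$ creates at least $c_1J^{d-1}/(4d)$ new bright cells.

After at most $C_3J$ such operations, with $C_3=C_3(d)$, the bright fraction is at least $1-\eta$. By \eqref{wchoice}, the logarithm of the level has decreased by at most
\[
C_3J\,\Gamma\ell\le4C_3\Gamma M\nu t .
\]
We fix $C_2\ge8C_3\Gamma$, large enough also for Step 2, and then fix $M$ so that \eqref{exc} holds. All the levels used are then at least $e^{-C_2M\nu t}$, and \eqref{claim} holds for $t$.

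By induction, \eqref{claim} holds for some $t\in[5r,10r)$. Hence $B_r(\bar x)$ contains an $e^{-10C_2MN}$-bright cell. This proves \eqref{goal}.
\end{proof}

\section{Proofs of Propositions \ref{slow} and \ref{steep}}

We begin with standard facts. Let $U$ be a strain in $B_r$, $r\le2$. The interior Schauder estimate \cite{Gi}, together with \eqref{korn}, gives
\begin{equation}\label{schauder}
\sup_{B_{r/2}}|U|+r^\alpha[U]_{C^\alpha(B_{r/2})}\le Cr^{-d/2}\|U\|_{L^2(B_r)}.
\end{equation}
Let $\PP_*$ be a constant tensor with $|\PP-\PP_*|\le Cr^\alpha$ in $B_r$. Solving for $\PP_*$ with the same Dirichlet data, we obtain a $\PP_*$-strain $U_*$ such that
\begin{equation}\label{freeze}
\sup_{B_{r/2}}|U-U_*|\le Cr^\alpha\sup_{B_r}|U|.
\end{equation}

Strains of constant tensors are analytic, with uniform Cauchy estimates. We use the following theorem \cite{Ve}, see also \cite[Theorem 4]{AEWZ}. If $|\partial^\beta F|\le A^{|\beta|}\beta!$ in $B_2$ for all $\beta$, and $S\subset B_1$ has measure at least $\eta$, then $\sup_{B_1}|F|\le C(\int_S|F|)^\tau$, with $C,\tau>0$ depending only on $d,A,\eta$.

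By a chain of balls, it follows that for fixed bounded connected open sets $\mathcal O'\Subset\mathcal O$, every $\PP_*$-strain in $\mathcal O$ satisfies
\begin{equation}\label{analytic}
\sup_{\mathcal O'}|U_*|\le C\|U_*\|_{L^2(S)}^{\tau}\|U_*\|_{L^2(\mathcal O)}^{1-\tau}
\qquad\text{if }S\subset\mathcal O',\ |S|\ge\eta.
\end{equation}

\begin{proof}[Proof of Proposition \ref{slow}]
Freeze the tensor at $x_0$. By \eqref{freeze}, $|U-U_*|\le Ct^\alpha e^N$ in $B_{2t}(x_0)$, and $t^\alpha\le e^{-\alpha N/c_*}$. For small $c_*$, the rescaled form of \eqref{analytic} gives
\[
\tfrac12\le|U_*(x_0)|\le C\Big(\sup_S|U|+Ce^{N-\alpha N/c_*}\Big)^\tau e^{(1-\tau)N}.
\]
The assertion follows if $c_*$ is small and $C_*$ is large.
\end{proof}

The next lemma counts the degrees of freedom of distant boundary values. The exponent $d-1$ is essential.

\begin{lem}[Approximate dimension]\label{dim}
Let $r_2/r_1\ge2$ and let $k\ge1$ be an integer. There is a space $\mathcal V$ of strains in $B_{r_2}$, with $\dim\mathcal V\le Ck^{d-1}$, such that every strain $U\in L^2(B_{r_2})$ satisfies
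\[
\inf_{V\in\mathcal V}\|U-V\|_{L^2(B_{r_1})}\le C(r_1/r_2)^{ck}\|U\|_{L^2(B_{r_2})}.
\]
\end{lem}

\begin{proof}
Let $q_r(U)=\int_{B_r}\PP U\cdot U$ and $r'=r(1+1/k)\le r_2$. Choose a linear map $U\mapsto u$ with $\E u=U$. Cover the middle third of the shell $B_{r'}\setminus B_r$ by at most $Ck^{d-1}$ balls of radius $r/(3k)$ which lie in the shell and have bounded overlap.

Require $u$ to be $L^2$-orthogonal to $\Ri$ on each ball. This imposes at most $C'k^{d-1}$ linear conditions. Test the equation with $\zeta u$, where $\zeta$ passes from $1$ to $0$ across the middle third. By \eqref{korn} on each ball, $q_r\le C(q_{r'}-q_r)$. Hence $q_r\le\vartheta q_{r'}$, with a fixed $\vartheta<1$, on a subspace of codimension at most $C'k^{d-1}$.

On any space of strains of dimension $n=\lceil2C'k^{d-1}\rceil$, the Gram determinants therefore satisfy $\det q_r\le\vartheta^{n/2}\det q_{r'}$. There is room for $ck\log(r_2/r_1)$ consecutive shells, so
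\[
\det q_{r_1}\le(r_1/r_2)^{2ckn}\det q_{r_2},
\]
with a smaller $c$. Thus every such space contains some $U\ne0$ with $q_{r_1}(U)\le(r_1/r_2)^{2ck}q_{r_2}(U)$. We take for $\mathcal V$ the spectral subspace of $q_{r_1}$ relative to $q_{r_2}$ above this threshold. Its dimension is less than $n$.
\end{proof}

We now describe the scattered fields. Let $\mathcal G$ be the closure of $\{\E\varphi:\varphi\in C_c^\infty\}$ in $L^2(\R^d,\Sy)$. For $F\in L^2$, let $\K F$ be the element of $\mathcal G$ such that
\[
\PP\,\K F-F\perp\mathcal G .
\]
The operator $\K$ is bounded and self-adjoint, and $\K F$ is a strain outside the support of $F$.

Applying \eqref{schauder} once in each variable, by duality, shows that away from the diagonal $\K$ has a kernel $K(y,x)=K(x,y)^t$, with
\begin{equation}\label{kernel}
|K(y,x)|\le C|x-y|^{-d}\qquad(0<|x-y|\le2).
\end{equation}
Its columns are strains in $y\ne x$, so \eqref{schauder} gives H\"older bounds in both variables. For a constant tensor $\PP_*$ we write $\K_*$ and $K_*(y-x)$. This kernel is homogeneous of degree $-d$.

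The following lemma is proved in the Appendix.

\begin{lem}[One pair of cells]\label{one}
Let $\PP_*$ be constant, let $Q,Q'$ be neighboring cells, and let $S\subset Q$, $O\subset Q'$ have measure at least $w^d/2$. Let $k\ge1$ and $n=k^{d-1}$. Then there are points $x_i\in S$, $y_i\in O$, unit matrices $a_i\in\Sy$, $1\le i\le n$, and a subspace of $\R^n$ of dimension at least $n/2$, on which
\[
\max_j\Big|\sum_it_iK_*(y_j-x_i)a_i\Big|\ge e^{-C_4k}w^{-d}\sum_i|t_i| .
\]
\end{lem}

From now on $w$ is small and
\[
\rho=w^5,\quad \alpha_1=\frac{\alpha^2}{2d+2},\quad k=\lfloor c_2\ell\rfloor,\quad n=k^{d-1},\quad k'=\lfloor c_3k\rfloor,\quad \omega=e^{-C_4k}w^{-d}.
\]
We fix $c_2$ so that $e^{-C_4k}\ge w^{\alpha_1/2}$. We fix $c_3$ so that the polynomial $\PP_*$-strains of degree less than $k'$ form a space of dimension at most $n/4$. This is possible because a polynomial solution is determined by its Cauchy data on a hyperplane.

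A \emph{probe} for $\PP_*$ at the neighbors $(Q,Q')$ is a pair of sets $(X,Y)$, each with at most $n$ points, with the following properties. The set $X\subset\rho\Z^d$ lies within distance $w/10$ of $Q$. The set $Y$ consists of centers of small cubes of $Q'$. Finally, there is a subspace $T\subset\Sy^X$, of dimension at least $n/4$, whose elements satisfy
\begin{gather}
\max_{y\in Y}\Big|\sum_{x\in X}K_*(y-x)\xi_x\Big|\ge\frac\omega2\,|\xi|,\qquad\text{where }|\xi|=\sum_{x\in X}|\xi_x|,\label{p1}\\
\sum_{x\in X}\xi_x\cdot\Pi(x)=0\quad\text{for every polynomial $\PP_*$-strain $\Pi$ of degree $<k'$.}\label{p2}
\end{gather}

The points of Lemma \ref{one} form a probe after any displacements of size $O(w^2)$ which bring them to the required positions. Indeed, the kernel changes by $O(w^{1-d})=o(\omega)$, and \eqref{p2} costs at most $n/4$ dimensions. If two points merge, we add their sources; the lower bound shows that no dimension is lost.

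\begin{lem}[Many pairs of cells]\label{many}
There is a constant $L$ such that the following holds for small $w$. For $b=1,\dots,p$, let $(X_b,Y_b)$ be a probe for a constant tensor $\PP_b$ at $(Q_b,Q_b')$, with subspace $T_b$. Suppose that the pairs lie in a ball of radius $1/2$ at mutual distances at least $Lw$, and that $|\PP-\PP_b|\le Cw^\alpha$ in $Q_b$. Put $X=\bigcup X_b$, $Y=\bigcup Y_b$. Then, for $\xi=(\xi_b)\in T=\bigoplus T_b$,
\begin{equation}\label{signal}
\max_{y\in Y}\Big|\sum_{x\in X}K(y,x)\xi_x\Big|\ge\frac\omega4\max_b|\xi_b|.
\end{equation}
\end{lem}

\begin{proof}
We first compare $K$ with the kernel $K_b$ of $\PP_b$. We have $\K-\K_b=\K(\PP_b-\PP)\K_b$. Let $F$ be supported within distance $w$ of $Q_b$. Within distance $\sqrt w$ of $Q_b$ we have $|\PP-\PP_b|\le Cw^{\alpha/2}$. Outside that region, $\K_bF$ has $L^2$ norm at most $Cw^{d/4}\|F\|_{L^2}$. Hence
\[
\|(\K-\K_b)F\|_{L^2}\le Cw^{\alpha/2}\|F\|_{L^2}.
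\]
Average both kernels over balls of radius $\delta w$ around $x\in X_b$ and $y\in Y_b$, and use their H\"older continuity. With $\delta=w^{\alpha/(2d+2)}$ this gives
\begin{equation}\label{diag}
|K(y,x)-K_b(y-x)|\le Cw^{-d}(w^{\alpha/2}\delta^{-d}+\delta^\alpha)\le Cw^{\alpha_1-d}.
\end{equation}

Next, let $y$ be at distance $\Delta\ge Lw$ from $Q_b$. For a unit matrix $a\in\Sy$, the function $\Psi(x)=K(x,y)a$ is a strain of size $C\Delta^{-d}$ in a ball of radius $\Delta/2$ around $Q_b$. We estimate $\sum_{x\in X_b}\xi_x\cdot\Psi(x)$ in two ways.

Constants are polynomial strains. Thus \eqref{p2} and \eqref{schauder} give the bound $C\Delta^{-d}(w/\Delta)^\alpha|\xi_b|$. Alternatively, replace $\Psi$ by a $\PP_b$-strain, using \eqref{freeze}, and subtract its Taylor polynomial of degree $k'-1$. This polynomial is again a $\PP_b$-strain. We get the bound $C\Delta^{-d}\big(\Delta^\alpha+(Cw/\Delta)^{k'}\big)|\xi_b|$.

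At most $C(\Delta/w)^d$ pairs lie at distance comparable to $\Delta$ from $y$. Sum over dyadic $\Delta$, using the first bound for $\Delta\ge\sqrt w$ and the second one otherwise. At a point $y\in Y_{b_0}$, all the probes with $b\ne b_0$ together contribute at most
\[
Cw^{-d}\big(w^{\alpha/2}+(C/L)^{k'}\big)\max_b|\xi_b| .
\]
For large $L$ this is $o(\omega)\max_b|\xi_b|$. Now choose $b_0$ with $|\xi_{b_0}|$ maximal, and apply \eqref{p1} and \eqref{diag}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{steep}]
By homogeneity let $\lambda=1$. Fix $w,z,t,R$. We shall bound the probability that some strain violates the statement. Put $\beta=w^{\Gamma/2}$, where $\Gamma\ge4d$ is to be chosen. The constants $C$ in this proof are independent of $\Gamma$ and $M$. We assume $w\le\kappa$.

Let $2^{-j_0}=\rho$, and condition on all the variables $h_{j,z'}$ with $j\ne j_0$. To each cell we attach a constant tensor: the value at its center of the series \eqref{random} with the level $j_0$ omitted. Probes will refer to these tensors, so that being a probe does not depend on the remaining variables.

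Let $p$ be the integer part of \eqref{count} divided by $C L^d$, with $C$ a large constant. If the statement fails, we can select $p$ of the offending pairs at mutual distances at least $Lw$.

\medskip\noindent\textbf{Step 1. Reduction to finitely many configurations.}
Let $U$ be an offending strain. For each selected pair apply Lemma \ref{one}, where $S$ is the union of the small cubes of $Q$ on which $\max|U|\ge1$, and $O$ is the union of those of $Q'$ on which $\max|U|\le\beta^2$. Move each $y_i$ to the center of its small cube.

The small cube of $x_i$ contains a point $x'$ with $|U(x')|\ge1$. Let $x''$ maximize $|U(x)|\exp(-|x-x'|/w^4)$ over $\overline{B_{2t}(z)}$. Then
\[
|x''-x'|\le Rw^4\le w^2,\qquad |U(x'')|\ge1,\qquad |U|\le e|U(x'')|\quad\text{in }B_{w^4}(x'').
\]
Move $x_i$ to a point of $\rho\Z^d$ nearest to $x''$, and apply \eqref{schauder} in $B_{w^4}(x'')$. In this way we obtain $p$ probes, with unions $X,Y$, and matrices $U_x\in\Sy$, $x\in X$, such that $|U_x|\ge\frac12$ and
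\begin{equation}\label{bad}
|U|\le e^R,\qquad |U(y)|\le\beta^2\ \ (y\in Y),\qquad |U-U_x|\le Cw^\alpha|U_x|\ \text{ in }B_{\rho/2}(x)\ \ (x\in X).
\end{equation}
The $U_x$ can be taken from a fixed net of relative mesh $w^\alpha$ in $\{\frac12\le|\xi|\le2e^R\}$. This net has at most $w^{-C}$ elements, since $R\le w^{-2}$. Call the probes, together with the $U_x$, a \emph{configuration}. There are at most $w^{-Cpn}$ configurations.

Fix one, and condition also on the variables $h_{j_0,x}$ with $x\notin X$. Only $h=(h_x)_{x\in X}$ remains random, and we write $\PP_h$ for the tensor. Thus
\begin{equation}\label{diff}
\PP_h-\PP_{h'}=\kappa\rho^s\sum_{x\in X}(h_x-h'_x)\,\chi\big((\cdot-x)/\rho\big).
\end{equation}
We call $h$ \emph{bad} if some $\PP_h$-strain $U$ in $B_{Mt}(z)$ satisfies \eqref{bad}.

Divide the range of each $h_x$ into equal cubes with side between $\beta/(2|U_x|)$ and $\beta/|U_x|$. Their products divide the range of $h$ into \emph{boxes}. We estimate the fraction of bad points in one box. Let $h^0$ be its center, and let $\K$ be the operator associated with $\PP_{h^0}$.

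\medskip\noindent\textbf{Step 2. A net for the incoming fields.}
For a bad $h$ in the box and a corresponding $U$, put
\[
F=(\PP_h-\PP_{h^0})U,\qquad U^0=U+\K F.
\]
Then $U^0$ is a $\PP_{h^0}$-strain in $B_{Mt}(z)$. Moreover $|F|\le C\beta$, and $F$ is supported in the balls $B_{\rho/2}(x)$, which are at distance at least $w$ from $Y$. Consider the seminorm
\[
[V]=\max\Big\{\max_{y\in Y}|V(y)|,\ \max_{x\in X}|U_x|^{-1}\|V\|_{L^2(B_{\rho/2}(x))}\Big\}.
\]
By \eqref{bad} and \eqref{kernel}, we have $[U^0]\le2$ and $\|U^0\|_{L^2(B_{Mt}(z))}\le Ce^R$. On strains, \eqref{schauder} gives $[V]\le Cw^{-d/2}\|V\|_{L^2(B_{2t}(z))}$.

By Lemma \ref{dim} with radii $2t$ and $Mt$, all these fields $U^0$ lie within $[\,\cdot\,]$-distance $\beta^2$ of one space, of dimension
\[
n_0\le C\Big(1+\frac{R+\Gamma\ell}{\log M}\Big)^{d-1}.
\]
Since $n$ is comparable to $\ell^{d-1}$, we can choose $C_0$, depending on $\Gamma$ but not on $M$, so that
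\begin{equation}\label{n0}
p\ge1,\qquad n_0\le pn/16.
\end{equation}
The fields $U^0$ are covered by $(C\beta^{-2})^{n_0}$ closed $[\,\cdot\,]$-balls of radius $2\beta^2$. Accordingly, the bad points of the box are covered by as many \emph{classes}. The classes are compact, by \eqref{schauder}.

\medskip\noindent\textbf{Step 3. Each class is thin.}
Let $h,h'$ belong to one class, with fields $U,F$ and $U',F'$. By \eqref{bad} and the definition of a class,
\[
|\K(F-F')|\le C\beta^2\ \text{ on }Y,\qquad
\|U-U'\|_{L^2(B_{\rho/2}(x))}\le C\beta^2|U_x|+C\beta\le C\beta|U_x| .
\]
Write $F-F'=(\PP_h-\PP_{h'})U+(\PP_{h'}-\PP_{h^0})(U-U')$. The last term has $L^2$ norm at most $C\beta^2$ on each ball $B_{\rho/2}(x)$. Hence, by \eqref{kernel},
\begin{equation}\label{upper}
\big|\K\big((\PP_h-\PP_{h'})U\big)\big|\le w^{-C}\beta^2\quad\text{on }Y.
\end{equation}

For $\xi\in\Sy$ define an element of $\mathcal L$ by
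\[
H_x(\xi)=\frac{\xi\otimes U_x+U_x\otimes\xi}{|U_x|^2}-\frac{(\xi\cdot U_x)\,U_x\otimes U_x}{|U_x|^4}.
\]
Then $H_x(\xi)U_x=\xi$ and $|H_x(\xi)|\le3|\xi|/|U_x|$. With $T$ as in Lemma \ref{many}, the space $\widetilde T=\{(H_x(\xi_x))_{x\in X}:\xi\in T\}$ has dimension at least $pn/4$.

Suppose that $h-h'\in\widetilde T$ corresponds to $\xi\in T$. By \eqref{diff}, \eqref{bad} and the H\"older continuity of $K$, for $y\in Y$,
\[
\K\big((\PP_h-\PP_{h'})U\big)(y)=\kappa\rho^{s+d}\sum_{x\in X}\Big(K(y,x)\xi_x+O\big(w^\alpha|x-y|^{-d}|\xi_x|\big)\Big).
\]
The error terms add up to $O(\ell w^{\alpha-d})\max_b|\xi_b|=o(\omega)\max_b|\xi_b|$. Comparing \eqref{signal} with \eqref{upper}, we conclude that
\[
|h_x-h'_x|\,|U_x|\le w^{-C}\beta^2\qquad(x\in X).
\]

Pass to the coordinates $h_x|U_x|/\beta$. The box now has sides between $\frac12$ and $1$, and its dimension $N'$ satisfies $N'\le Cpn\le w^{-C}$. A class meets every translate of $\widetilde T$ in a set of diameter at most $w^{-C}\beta$. By Fubini's theorem, the class fills a fraction of the box not exceeding
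\[
(2\sqrt{N'})^{N'}(w^{-C}\beta)^{\dim\widetilde T}\le w^{-Cpn}\beta^{pn/4}.
\]

\medskip\noindent\textbf{Step 4. Conclusion.}
Sum over the classes, using \eqref{n0}, and then over the boxes and the configurations. The probability of failure for the given $w,z,t,R$ is at most
\[
w^{-Cpn}\beta^{pn/8}=w^{(\Gamma/16-C)pn}.
\]
We fix $\Gamma$ so that this is at most $w^{d+4}$. For each $w$ there are $O(w^{-d-3})$ choices of $(z,t,R)$. Since $w$ runs through the powers of $1/2$, the Borel--Cantelli lemma completes the proof.
\end{proof}

\section{Proof of Theorem \ref{stab}}

Fix a tensor for which Theorem \ref{main} holds. The rest of the argument is deterministic, and constants may now depend on all the quantities listed in Theorem \ref{stab}. The energies of the solutions $u_1,u_2$ are bounded uniformly in the inclusions. We may assume that $\epsilon$ is small.

Let $b_i$ be the signed distance from $\partial D_i$, positive outside $D_i$. For small $\delta$, let $G_\delta$ be the component of $\{x\in\Omega:b_1>\delta,\ b_2>\delta\}$ adjacent to $\partial\Omega$. Let $H_\delta$ be the $\delta/2$-neighborhood of $G_\delta\cap\{\dist(\cdot,\partial\Omega)>\rho_0/2\}$.

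\medskip\noindent\textbf{Step 1. Continuation from $\Sigma$.}
Enlarge $\Omega$ to $\widetilde\Omega$ by adding a small coordinate cylinder which meets $\partial\Omega$ only in $\Sigma$. Extend $v=u_1-u_2-g-z$ by zero to $\widetilde\Omega\setminus\Omega$. The two loads are equal, so
\[
\int\PP\,\E v\cdot\E\varphi=-\int_\Omega\PP\,\E z\cdot\E\varphi
\]
for all $\varphi\in C_c^\infty(\widetilde\Omega\setminus\overline{D_1\cup D_2})$. Let $\tilde z\in H_0^m(\widetilde\Omega)$ solve the equation with this right-hand side in all of $\widetilde\Omega$. Then $\|\tilde z\|_{H^m}\le C\epsilon$. Thus $v-\tilde z$ is a solution outside the inclusions, and its norm is $O(\epsilon)$ on a fixed ball of $\widetilde\Omega\setminus\overline\Omega$.

Apply \eqref{3s} and \eqref{korn} along chains of balls of radii at least $c\delta$, starting from that ball. After adding an element of $\Ri$ to $u_2$, we get
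\begin{equation}\label{cauchy}
\|u_1-u_2\|_{H^m(H_\delta)}\le C\delta^{-C}\epsilon^{\theta^{n(\delta)}},
\end{equation}
where $n(\delta)$ bounds the number of balls in a chain. We can always take $n(\delta)\le C\delta^{-d}$.

In the next two steps we prove that, \emph{if the right-hand side of \eqref{cauchy} is at most $\delta^3$, then}
\begin{equation}\label{energy}
\int_{D_2\setminus\overline{D_1}}|\E u_1|^2\le C\delta^{c}.
\end{equation}
The same holds with the indices exchanged.

\medskip\noindent\textbf{Step 2. Cavities.}
By the Schauder estimates for the traction problem (see \cite{ADN,Gi}), $u_i$ is bounded modulo $\Ri$ in $C^{1,\alpha}$, away from $\partial\Omega$ and up to $\partial D_i$. We normalize $u_1$ accordingly. The stress $\sigma_i=\PP\,\E u_i$ satisfies $|\sigma_i\nabla b_i|\le C\delta^\alpha$ where $0<b_i<2\delta$.

Let $\zeta$ be smooth, with $0\le\zeta\le1$, $\zeta=0$ on $(-\infty,1]$ and $\zeta=1$ on $[2,\infty)$. Put $\psi=1-\zeta(b_1/\delta)\zeta(b_2/\delta)$ in $G_\delta$, and $\psi=1$ in the rest of $\Omega$. Testing with $\psi u_1$ gives
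\[
\int_{\Omega\setminus\overline{D_1}}\psi\,\sigma_1\cdot\E u_1=-\int(\sigma_1\nabla\psi)\cdot u_1 .
\]
The gradient $\nabla\psi$ is a sum of two terms $O(\delta^{-1})\nabla b_i$, each supported in a subset of $H_\delta\cap\{b_i\le2\delta\}$, of measure $O(\delta)$. In the term with $i=2$ we replace $\sigma_1$ by $\sigma_2$, using \eqref{cauchy}. The right-hand side is therefore $O(\delta^\alpha+\delta^2)$. Since $\psi=1$ on $D_2$, we obtain \eqref{energy}.

\medskip\noindent\textbf{Step 3. Rigid inclusions in plates.}
Let $g_i$ be the affine function equal to $u_i$ on $D_i$. Caccioppoli's inequality and Gehring's lemma \cite{Gi} bound $\nabla^2u_i$ in $L^q$ away from $\partial\Omega$, for some $q>2$. Put $\varsigma=1-2/q$. Then $\nabla u_i$ is bounded in $C^\varsigma$ there. By the Poincar\'e and H\"older inequalities, for small $r$,
\begin{equation}\label{strip}
\sum_{j=0}^2r^{j-2}\|\nabla^j(u_i-g_i)\|_{L^2(\{b_i<2r\})}\le Cr^{\varsigma/2}.
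\end{equation}
By a cutoff of a compact set $A$ at scale $r$ we mean a function $\psi$ which equals $1$ on $A$, vanishes at distance $r$ or more from $A$, and satisfies $|\nabla^j\psi|\le Cr^{-j}$ for $j\le2$. We distinguish two cases.

\emph{Case i): some point of $\overline{G_\delta}$ is within $2\delta$ of both inclusions.} On the ball of radius $\delta/2$ around this point, compare $g_1$, $u_1$, $u_2$ and $g_2$. We find $\|g_1-g_2\|_{C^1(\Omega)}\le C\delta^\varsigma$.

Let $r=\delta^{\varsigma/4}$, and let $\psi$ be a cutoff of $A=\Omega\setminus G_r$ at scale $r$. The function $\varphi=\psi(u_1-g_1)$ is admissible in \eqref{direct} for $D_1$, and $f(\varphi)=0$. Each point of $\operatorname{supp}\psi\setminus A$ lies in $H_\delta$ and within $2r$ of $D_1$ or $D_2$. Near $D_2$ write
\[
u_1-g_1=(u_1-u_2)+(u_2-g_2)+(g_2-g_1).
\]
By \eqref{cauchy} and \eqref{strip}, $\|\nabla^2\varphi\|_{L^2(\Omega\setminus A)}\le Cr^{\varsigma/2}$. Since $\varphi=u_1-g_1$ on $A\supset D_2$, equation \eqref{direct} gives \eqref{energy}.

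\emph{Case ii): there is no such point.} Let $A$ be the component of $\Omega\setminus G_\delta$ which contains $D_2$. Its complement in the sphere is connected, so $\partial A$ is connected. Consequently $b_j=\delta$ on all of $\partial A$, for one index $j$.

If $\Omega\setminus G_\delta$ has another component, then that component contains $\{b_1\le\delta\}$, and $j=2$. By the assumption of this case, it is at distance more than $\delta$ from $A$. So a cutoff $\psi$ of $A$ at scale $\delta$ is constant on $D_1$, and $\operatorname{supp}\psi\setminus A$ lies in $H_\delta\cap\{b_j\le2\delta\}$. Thus $\varphi=\psi(u_1-g_j)$ is admissible. As before, $\|\nabla^2\varphi\|_{L^2(\Omega\setminus A)}\le C\delta^{\varsigma/2}$, and \eqref{energy} follows.

\medskip\noindent\textbf{Step 4. A lower bound.}
Fix a ball $B$ compactly contained in the connected collar $\{x\in\Omega:\dist(x,\partial\Omega)<\rho_0\}$. We claim that $\|\E u\|_{L^2(B)}\ge c$ for all admissible inclusions. Otherwise, a weak limit would be a solution in the collar, with load $f$ and with zero strain in $B$. By Theorem \ref{main} its strain would vanish in the whole collar, and then $f=0$.

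Put
\[
\mathfrak d=\max\{d_{\mathcal H}(\overline{D_1},\overline{D_2}),\ d_{\mathcal H}(\R^d\setminus D_1,\R^d\setminus D_2)\}.
\]
Then $d_{\mathcal H}(\partial D_1,\partial D_2)\le\mathfrak d$ and $|b_1-b_2|\le2\mathfrak d$. Suppose $\mathfrak d>0$. By the regularity of the boundaries, after exchanging the indices if necessary, $D_2\setminus\overline{D_1}$ contains a ball of radius $c\mathfrak d$. It is joined to $B$ in $\Omega\setminus\overline{D_1}$ by a chain of $C(1+|\log\mathfrak d|)$ balls, with radii proportional to their distances from the boundary. Iterating \eqref{3s}, we obtain
\begin{equation}\label{lower}
\int_{D_2\setminus\overline{D_1}}|\E u_1|^2\ge\exp(-C\mathfrak d^{-C}).
\end{equation}

\medskip\noindent\textbf{Step 5. Conclusion.}
With $n(\delta)\le C\delta^{-d}$, estimate \eqref{energy} holds for $\delta=C(\log|\log\epsilon|)^{-1/d}$. By \eqref{lower}, $\mathfrak d$ tends to zero with $\epsilon$, uniformly in the inclusions.

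Near the boundaries the $b_i$ are uniformly of class $C^{1,1}$, so that $|\nabla b_1-\nabla b_2|\le C\sqrt{\mathfrak d}$ there. For small $\epsilon$, both distances therefore increase at rate at least $1/2$ along the exterior normals of $\partial D_1$, up to a fixed distance. Following these normals, we may take $n(\delta)\le C\log(1/\delta)$ in \eqref{cauchy}. Hence \eqref{energy} holds with $\delta=|\log\epsilon|^{-c}$. Together with \eqref{lower}, this gives
\[
\exp(-C\mathfrak d^{-C})\le C|\log\epsilon|^{-c},
\]
that is, $\mathfrak d\le C(\log|\log\epsilon|)^{-\mu}$. \qed

\section{Appendix}

\begin{proof}[Proof of Lemma \ref{one}]
By homogeneity we may suppose that $Q,Q'$ are unit cubes, with $Q$ centered at the origin. Let $A=\{5d<|x|<6d\}$. We denote by $s_n$ the $n$-th singular value of an operator. Singular values do not change under complexification, so we may use complex solutions.

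\medskip\noindent\textbf{Step 1. From the shell $A$ to $Q$.}
Choose $n=k^{d-1}$ distinct nonzero vectors $\xi\in2\pi\Z^{d-1}$ with $|\xi|\le Ck$. For each of them, ellipticity provides a complex root $\tau$ of the characteristic equation, with $|\tau|\le C|\xi|$, and a solution
\[
u_\xi=a\,e^{i(\xi\cdot x'+\tau x_d)},\qquad|a|=1.
\]
In both models $|\E u_\xi|\ge|u_\xi|$. The strains $\E u_\xi$ are mutually orthogonal in $L^2(Q)$. Hence every $u$ in the span of the $u_\xi$ satisfies
\[
\|u\|_{H^m(B_{6d})}\le e^{Ck}\|\E u\|_{L^2(Q)}.
\]
Let $\zeta\in C_c^\infty(B_{6d})$ equal $1$ near $\overline{B_{5d}}$. The functional $\varphi\mapsto\int\PP_*\E(\zeta u)\cdot\E\varphi$ depends only on $\varphi|_A$, and it vanishes on $\Ri$. Since $A$ is connected, \eqref{korn} shows that it equals $\int F\cdot\E\varphi$ for some $F\in L^2(A)$. We can take $F$ linear in $u$, with $\|F\|_{L^2}\le C\|u\|_{H^m(B_{6d})}$. Then $\K_*F=\E(\zeta u)$, and therefore
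\[
s_n(1_Q\K_*1_A)\ge e^{-Ck}.
\]

\medskip\noindent\textbf{Step 2. From $S$ to $O$.}
If two operators satisfy $\|T_1F\|\le C\|T_2F\|^\tau\|F\|^{1-\tau}$, the max-min principle gives $s_n(T_2)\ge c\,s_n(T_1)^{1/\tau}$. For $F\in L^2(Q)$, the field $\K_*F$ is a strain in the connected complement of $Q$. So \eqref{analytic} gives such an inequality for $T_1=1_A\K_*1_Q$ and $T_2=1_O\K_*1_Q$. It gives another one for $T_1=1_Q\K_*1_O$ and $T_2=1_S\K_*1_O$. Since $\K_*$ is self-adjoint, we conclude that
\[
s_n(1_O\K_*1_S)\ge e^{-Ck}.
\]

\medskip\noindent\textbf{Step 3. Choice of the points.}
Fix an orthonormal basis $\mathfrak B$ of $\Sy$, and regard $1_O\K_*1_S$ as a scalar integral operator from $L^2(S\times\mathfrak B)$ to $L^2(O\times\mathfrak B)$. The squared Hilbert--Schmidt norm of its $n$-th exterior power is
\[
\frac1{(n!)^2}\int_{(O\times\mathfrak B)^n}\int_{(S\times\mathfrak B)^n}\Big|\det\big(K_*(y_j-x_i)a_i\cdot a_j'\big)_{i,j}\Big|^2 .
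\]
This is at least $(s_1\cdots s_n)^2\ge e^{-Cnk}$. Hence, for some choice of $(x_i,a_i)$ and $(y_j,a_j')$, the determinant has modulus at least $e^{-Cnk}$. The entries of the matrix are bounded, so its norm is at most $Cn\le e^{Ck}$. It follows that at least half of its singular values are at least $e^{-C'k}$. The span of the corresponding singular vectors is the required subspace; the change of norms in $\R^n$ is absorbed in $e^{-C_4k}$.
\end{proof}

\end{document}
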